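\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sss}{S^2\times S^2}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\TDiff}{TDiff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\THomeo}{THomeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tor}{Tor}

\title[Stable finiteness in dimension four]{Stable finiteness for families of diffeomorphisms and embeddings in dimension four}
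\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The higher homotopy groups of the diffeomorphism group of a closed simply connected $4$-manifold can be infinitely generated. We prove that this phenomenon is always unstable. For every such manifold and in every degree, the families that become trivial after connected sums with $\sss$ form a subgroup with finitely generated quotient. The same holds for the homology of the identity component and of the classifying space of the Torelli group, and all of these quotients satisfy representation stability. A rational homology class of the Torelli classifying space is stably trivial exactly when its twisted Miller--Morita--Mumford numbers vanish. In particular, it is stably trivial if it is topologically trivial.

The proof applies multiple disjunction for circles to an iterated commutator of isotopies. This gives a relation among transvections acting on the stabilized homotopy groups, from which finite generation is deduced.
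\end{abstract}

\maketitle

\section{Introduction}

Connected sum with $\sss$ has long been known to simplify smooth $4$-dimensional topology. Wall~\cite{wall2} showed that homotopy equivalent closed simply connected $4$-manifolds become diffeomorphic after finitely many such stabilizations. By work of Kreck and Quinn~\cite{kreck,quinn,gghkp}, a diffeomorphism of such a manifold that acts trivially on homology becomes isotopic to the identity. There are parallel results for embedded surfaces~\cite{akmrs,gop}. All of these theorems are about path components.

Gauge theory has since found a great deal in the higher homotopy groups. Baraglia~\cite{baraglia} and Lin~\cite{lin} gave simply connected $4$-manifolds for which $\pi_1(\Diff)$ has infinite rank. For every $k$, Auckly and Ruberman~\cite{AR} gave examples where $\pi_k(\Diff)$ and the corresponding homology groups have infinite rank. Their families are built so as to die under stabilization. They point out that no general stabilization theorem is available for $k\geq1$, and that the stable behavior of the subgroups found by Baraglia and Lin is unknown. They also ask how their results relate to representation stability. In this paper we show that infinite generation never survives stabilization.

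Write $\Diff(X,B^4)$ for the group of diffeomorphisms of $X$ that are the identity near a ball. Write $\Diff^0(X,B^4)$ for its identity component and $\TDiff(X,B^4)$ for the Torelli subgroup, which acts trivially on $H_2(X)$. Forming connected sums inside the ball gives homomorphisms
\[
\Diff(X,B^4)\to \Diff(X\#n(\sss),B^4),
\]
and likewise for the two subgroups. A homotopy or homology class is \emph{stably trivial} if its image is zero for some $n$.

\begin{theorem}\label{T:main}
Let $X$ be a closed simply connected smooth $4$-manifold and let $k\geq1$. In each of the following groups, the stably trivial elements form a subgroup with finitely generated quotient:
\begin{enumerate}
\item $\pi_k(\Diff(X,B^4))$;
\item $H_k(\Diff^0(X,B^4);\Z)$;
\item $H_k(B\TDiff(X,B^4);\Z)$.
\end{enumerate}
\end{theorem}

The model for this statement is the finiteness theorem of Kupers~\cite{kupers} and Bustamante, Krannich and Kupers~\cite{BKK}. For a closed simply connected manifold of even dimension at least $6$, it says that the higher homotopy groups of the diffeomorphism group are finitely generated. Its proof uses homological stability, which is false in dimension $4$ by Konno and Lin~\cite{konnolin}. It also uses embedding calculus in codimension at least $3$, which does not cover the $2$-handles of a $4$-manifold. See~\cite{konno} for a survey of the failure of finiteness in dimension $4$.

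The closest earlier result in dimension $4$ is that of Galatius and Randal-Williams~\cite{GRW}, who computed the homology of the classifying space of the diffeomorphism group after infinitely many stabilizations. We use their theorem, but it does not by itself bound the groups in Theorem~\ref{T:main}. It sees those groups only as coefficients for the homology of an orthogonal group. So it cannot rule out a module such as the free abelian group on all classes of square $-2$, which is what Baraglia's loops might lead one to expect.

Two new ingredients rule out such modules. The first is geometric. A summand $\sss$ arises from surgery on a circle, and Wall~\cite{wall1} realized transvections of the intersection form by pushing that circle around. Given a $k$-parameter family, we push $k+3$ circles and form an iterated commutator, a device suggested by the commutator construction of~\cite{AR}. Circles have codimension $3$, so the disjunction theorem of Goodwillie and Klein~\cite{GK} applies, and it shows that the commutator is null-homotopic. The second ingredient is algebraic. The Transvection Theorem~\ref{T:trans} says that this relation turns finite generation over the orthogonal group into finite generation over the symmetric group. The idea of deriving finiteness from unipotence of transvections and bounded generation is taken from Gaifullin's work on Torelli groups of surfaces~\cite{gaifullin}, where the unipotence has a different source.

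The symmetric groups act by permuting the $\sss$ summands, and Theorem~\ref{T:main} is the case $n=0$ of a result about this action. Let $\bar A(X)$ denote any one of the three groups in Theorem~\ref{T:main}, modulo its stably trivial elements.

\begin{theorem}\label{T:FI}
The groups $\bar A(X\#n(\sss))$, $n\geq0$, form a finitely generated $\mathrm{FI}$-module over $\Z$.
\end{theorem}

In other words, a finite list of classes generates all of these groups under stabilization and permutation of summands. By~\cite{CEF}, the ranks are given by a polynomial in $n$ for large $n$, and the rational representations of the symmetric groups are uniformly representation stable. Thus representation stability holds in dimension $4$ once the stably trivial classes are divided out.

In rational homology we can say exactly which classes are stably trivial. Let $\mathcal E\to B\TDiff(X,B^4)$ be the universal $X$-bundle, with the section $s$ given by the center of the ball. Each $x\in H^2(X;\Q)$ extends uniquely to a class in $H^2(\mathcal E,s;\Q)$. Let $c$ be a monomial of degree greater than $4$ in these classes and in the classes $\eu$ and $p_1$ of the vertical tangent bundle, where $\eu$ is the Euler class. The integral of $c$ over the fiber is the \emph{twisted Miller--Morita--Mumford class} $\kappa_c$, as in~\cite{KRW}.

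\begin{theorem}\label{T:MMM}
For $k\geq1$, a class in $H_k(B\TDiff(X,B^4);\Q)$ is stably trivial if and only if every product of classes $\kappa_c$ vanishes on it.
\end{theorem}

The classes $\kappa_c$ are topological invariants, so we obtain a version of the theorems of Wall and Quinn for families. Here $\THomeo$ is the topological Torelli group.

\begin{corollary}\label{C:top}
Every class in
\[
\ker\bigl[H_k(B\TDiff(X,B^4);\Q)\to H_k(B\THomeo(X,B^4);\Q)\bigr]
\]
is stably trivial.
\end{corollary}

\begin{corollary}\label{C:loops}
There is an integer $N=N(X)>0$ such that the following are equivalent for $\alpha\in\pi_1(\Diff(X,B^4))$:
\begin{enumerate}
\item $N\alpha$ is stably trivial;
\item for all $x\in H^2(X;\Q)$, the classes $x^3$, $x\,p_1$ and $x\,\eu$ vanish on the total space of the $X$-bundle over $S^2$ with clutching function $\alpha$.
\end{enumerate}
They hold whenever $\alpha$ is trivial in $\pi_1(\Homeo(X,B^4))$.
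\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}
\item Fixing a ball costs little. The cokernel of $\pi_k(\Diff(X,B^4))\to\pi_k(\Diff(X))$ embeds in $\pi_k$ of the frame bundle of $X$, which is finitely generated. Hence every $\Z^\infty\subset\pi_k(\Diff(X))$ has a subgroup of finite corank that is represented by stably trivial families. This applies to the subgroups of Baraglia and Lin.
\item The case $X=S^4$ is included. By the Alexander trick and Corollary~\ref{C:loops}, the loops of infinite order in $\Diff_\partial(D^4)$ found by Watanabe~\cite{watanabe} have stably trivial multiples.
\item We obtain no bound on the number of stabilizations needed to kill a stably trivial class.
\end{enumerate}
\end{remark}

Auckly and Ruberman also found infinitely generated homotopy groups for spaces of embedded $2$-spheres. Here too there is a stable finiteness theorem. Put $X_0=X\setminus\operatorname{int}B^4$, and stabilize embeddings in $X_0$ by forming connected sums in $B^4$.

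\begin{theorem}\label{T:emb}
Let $J\colon S^2\to \operatorname{int}X_0$ be an embedding with self-intersection $0$ or $\pm1$ and simply connected complement. For $k\geq2$, the quotient of $\pi_k(\Emb(S^2,X_0),J)$ by its stably trivial elements is finitely generated.
\end{theorem}

Theorems~\ref{T:main} and~\ref{T:FI} are proved in Section~\ref{S:finite}, except for the Transvection Theorem, whose proof is postponed to Section~\ref{S:trans}. Theorem~\ref{T:MMM} and its corollaries are proved in Section~\ref{S:conseq}, and Theorem~\ref{T:emb} in Section~\ref{S:emb}.

\medskip\noindent
\textbf{Conventions:} Throughout, $X$ is closed, oriented, smooth and simply connected. Homology has integer coefficients unless others are shown. Homotopy and homology groups of an increasing union of diffeomorphism groups or embedding spaces are understood as direct limits. We write $[g,h]=ghg^{-1}h^{-1}$.

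\section{Stabilized families}\label{S:stable}

We begin by assembling all stabilizations of $X$ into one open manifold. We then describe the class of modules to which the homotopy groups of its diffeomorphism group will be shown to belong.

\subsection{The stable diffeomorphism group and its subgroups}\label{s:groups}
Identify $B^4$ minus its center with $\{|x|\geq1\}\subset\R^4$. For $i\geq1$ let $\beta_i$ be the ball of radius $\frac14$ about $(i+\frac12,0,0,0)$. Let $\nu_i\subset\operatorname{int}\beta_i$ be translates of one copy of $S^1\times D^3$. Do surgery on the core of each $\nu_i$, inside the interior of $\nu_i$, with the framing that produces a summand $\sss$. Call the resulting open manifold $X_\infty$. The compact part bounded by the sphere $|x|=n+1$ is denoted $X_n$; it is $X\#n(\sss)$ with a ball removed.

We have an orthogonal splitting
\[
H_2(X_\infty)=H_2(X)\oplus L,\qquad L=\bigoplus_{i\geq1}L_i .
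\]
Here $L_i$ has a hyperbolic basis $e_i,f_i$, and $e_i$ is the meridian sphere of $\nu_i$. We write $L_{\leq n}$ and $L_{>n}$ for the evident partial sums. Put
\[
\Gamma_n=O(L_{\leq n})=O_{n,n}(\Z),\qquad \Gamma=\bigcup_n\Gamma_n .
\]
Let $\Sigma\subset\Gamma$ be the group of finitely supported permutations of the indices. Let $\Gamma^{(n)}\subset\Gamma$ and $\Sigma^{(n)}\subset\Sigma$ be the subgroups that fix $L_{\leq n}$ pointwise. Shifting indices identifies them with $\Gamma$ and $\Sigma$.

Let $\cD_n=\Diff(X\#n(\sss),B^4)$ be the group of diffeomorphisms of $X_\infty$ supported in the interior of $X_n$, and let $\cD=\bigcup\cD_n$. We use three subgroups
\[
\cD^0\subset\cT\subset\cG\subset\cD .
\]
They are the identity component, the subgroup acting trivially on $H_2(X_\infty)$, and the subgroup acting trivially on the summand $H_2(X)$. Thus $\cT$ is the kernel of $\cG\to\Gamma$.

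\begin{lemma}\label{L:pi0}
For every $n$ the following hold.
\begin{enumerate}
\item Each element of $\Gamma^{(n)}$ is induced by an element of $\cG$ that is the identity on $X_n$.
\item The group $\pi_0(\cT)$ has order at most $2$, and each of its elements has a representative that is the identity on $X_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is known; compare~\cite{giansiracusa}. By Wall~\cite{wall1}, every isometry of the form of $\#(m-n)(\sss)$ is induced by a diffeomorphism. After an isotopy it fixes two disjoint balls, whose complement is the region between $\partial X_n$ and $\partial X_m$. This proves (1).

By~\cite{kreck,quinn,gghkp}, an element of $\cT$ is isotopic to the identity on the closed manifold $X\#m(\sss)$ for all large $m$. The kernel of $\pi_0(\cD_m)\to\pi_0(\Diff(X\#m(\sss)))$ is a quotient of $\pi_1(SO(4))$, and is generated by the twist in a collar of $\partial X_m$. This proves (2).
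\end{proof}

A $\Gamma$-module is \emph{tame} if each of its elements is fixed by some $\Gamma^{(n)}$, and tame $\Sigma$-modules are defined in the same way. Diffeomorphisms with disjoint supports commute. So Lemma~\ref{L:pi0} shows that conjugation by $\cG$ makes the homotopy and homology groups of $\cD^0$ and $B\cT$ into tame $\Gamma$-modules. It also shows that $B\cT$ is a simple space.

We will need preferred lifts of permutations. For $\sigma\in\Sigma^{(n)}$, move finitely many of the balls $\beta_i$ by translations and dilations within $\{|x|>n+1\}$, keeping all the balls disjoint, until $\beta_i$ reaches $\beta_{\sigma(i)}$. Extend this motion to a compactly supported isotopy. Its final map extends over the surgeries to an element $\hat\sigma\in\cG$ that induces $\sigma$ and is the identity on $X_n$. Ordered configuration spaces of a simply connected $4$-manifold are simply connected. Hence $\sigma\mapsto\hat\sigma$ is well defined and multiplicative up to isotopy relative to $X_n$.

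\subsection{Modules of finite type}
An $\mathrm{FI}$-module is a functor from finite sets and injections to abelian groups. We use the theorem of Church, Ellenberg, Farb and Nagpal~\cite{CEFN} that submodules of finitely generated $\mathrm{FI}$-modules are finitely generated.

\begin{definition}
A $\Sigma$-module has \emph{finite type} if it is tame and finitely generated over $\Z[\Sigma]$. A $\Gamma$-module has \emph{finite type} if it is tame and its restriction to $\Sigma$ has finite type.
\end{definition}

Let $P_d=\Z[\Sigma/\Sigma^{(d)}]$, the free abelian group on $d$-tuples of distinct indices. The $\Sigma$-modules of finite type are the quotients of finite sums of the $P_d$. For example, $L\cong P_1\oplus P_1$. The next two lemmas collect standard facts; see~\cite{KM} for similar arguments.

\begin{lemma}\label{L:type}
Let $A$ and $A'$ be $\Sigma$-modules of finite type.
\begin{enumerate}
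\item Every subquotient of $A$ has finite type, and so does every tame extension of $A$ by $A'$.
\item The modules $A\otimes A'$, $\Tor(A,A')$ and $H_q(K(A,j))$ for $j\geq1$ have finite type.
\item The invariants $U(A)_n=A^{\Sigma^{(n)}}$ form a finitely generated $\mathrm{FI}$-module. In particular, each of them is a finitely generated abelian group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A finite sum of the $P_d$ is the direct limit of a finitely generated free $\mathrm{FI}$-module. A $\Sigma$-submodule meets that $\mathrm{FI}$-module in a submodule, which has finitely many generators, and these generate the $\Sigma$-submodule. The other assertions are immediate.

(2) The module $P_c\otimes P_d$ is a finite sum of modules $P_b$, which handles tensor products. Choose $P\twoheadrightarrow A$ with $P$ a finite sum of the $P_d$, and let $K$ be the kernel. Then $\Tor(A,A')\subset K\otimes A'$.

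By (1) we can continue to a resolution of $A$ by such finite sums. The Dold--Kan construction turns it into a simplicial model $K_\bullet$ for $K(A,j-1)$ in which each $K_p$ is again such a sum. The spectral sequence for $K(A,j)=|BK_\bullet|$ has $E^1_{p,q}=\Lambda^qK_p$, which has finite type. Its abutment is tame, because $H_q(K(-,j))$ commutes with direct limits.

(3) Any injection $u$ of the index set into itself acts injectively on $A$. Indeed, if $a$ is fixed by $\Sigma^{(n)}$, set $ua=\sigma a$ for any $\sigma\in\Sigma$ that agrees with $u$ on $1,\dots,n$. This gives the $\mathrm{FI}$-structure.

We induct on a number $d$ such that $A$ is a quotient of a finite sum of $P_c$ with $c\leq d$. Let $s(i)=i+1$, and regard $A''=A/sA$ as a module over $\Sigma^{(1)}\cong\Sigma$. We have $P_c/sP_c\cong P_{c-1}^{\oplus c}$, which is zero for $c=0$. So $U(A'')$ is finitely generated by induction. Taking invariants is left exact, so the $\mathrm{FI}$-module $n\mapsto U(A)_{n+1}/sU(A)_n$ embeds in $U(A'')$ and is finitely generated. Lifts of its generators, together with $U(A)_0$, generate $U(A)$. Finally, $U(A)_0=A^\Sigma$ is finitely generated by (1).
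\end{proof}

\begin{lemma}\label{L:serre}
Let $\Sigma$ act up to based homotopy on a connected simple space $Y$, with tame homotopy and homology groups. If $\pi_j(Y)$ has finite type for $j<k$, then the Hurewicz map $\pi_j(Y)\to H_j(Y)$ has kernel and cokernel of finite type for $1\leq j\leq k$. In particular, all $\pi_j(Y)$ have finite type if and only if all $H_j(Y)$ do.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of modules having a finite filtration with quotients of finite type. By Lemma~\ref{L:type} it is closed under subquotients, extensions, $\otimes$ and $\Tor$. Its tame members have finite type. Let $Y_j$ be the $j$th Postnikov stage. The Serre spectral sequences of $K(\pi_j(Y),j)\to Y_j\to Y_{j-1}$ are $\Sigma$-equivariant, and show inductively that all homology groups of $Y_j$ lie in $\mathcal C$ for $j<k$. Now use the exact sequence
\[
H_{j+1}(Y_{j-1})\to\pi_j(Y)\to H_j(Y)\to H_j(Y_{j-1}).\qedhere
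\]
\end{proof}

\subsection{Stable homology}
We need two homological inputs. The first concerns $\Gamma$.

\begin{lemma}\label{L:arith}
If $A$ is a $\Gamma$-module of finite type, then $H_p(\Gamma;A)$ is finitely generated for every $p$.
\end{lemma}

\begin{proof}
Put $A_n=A^{\Gamma^{(n)}}$. An isometric embedding $L_{\leq m}\to L_{\leq n}$ extends to an element of $\Gamma_n$, which is unique up to right multiplication by $\Gamma^{(m)}$. So $L_{\leq n}\mapsto A_n$ is a functor on hyperbolic lattices and isometric embeddings. As an $\mathrm{FI}$-module it lies in $U(A)$, and so it is finitely generated.

Such a functor $F$ has \emph{finite degree} if it vanishes in large rank or, recursively, if $F\to F(-\oplus L_1)$ is injective in large rank with cokernel of finite degree. For a finitely generated $\mathrm{FI}$-module, the kernel of this map is finitely generated torsion and so vanishes in large rank. The cokernel is generated in lower degrees. Hence our functor has finite degree.

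Twisted homological stability for $O_{n,n}(\Z)$~\cite[\S5.4]{RWW} says that, for a functor of finite degree, $H_p(\Gamma_n;A_n)\to H_p(\Gamma_{n+1};A_{n+1})$ is an isomorphism for all large $n$. So $H_p(\Gamma;A)\cong H_p(\Gamma_n;A_n)$ for some $n$. This group is finitely generated, because $A_n$ is finitely generated and arithmetic groups are of type $FP_\infty$~\cite{BS}.
\end{proof}

The second input concerns $B\cG$. The classes $\kappa_c$ of the introduction are defined on $B\cG$, because $\cG$ fixes the summand $H^2(X)$.

\begin{proposition}\label{P:GRW}
Each $H_k(B\cG)$ is finitely generated. The ring $H^*(B\cG;\Q)$ is polynomial on the $\kappa_c$, where $c$ runs over a monomial basis of $\Q[\eu,p_1]\otimes\operatorname{Sym}H^2(X;\Q)$ in degrees greater than $4$.
\end{proposition}

\begin{proof}
We use~\cite[Theorem 1.5]{GRW}, which is valid in dimension $4$. Let $\theta\colon B\to BO(4)$ be a tangential structure. Consider the moduli space of $4$-manifolds with a fixed non-empty boundary and a $\theta$-structure whose underlying map to $B$ is $2$-connected. The theorem says that the homotopy colimit of these spaces, under connected sum with $\sss$ carrying a standard $\theta$-structure, maps by a homology isomorphism to $\Omega^\infty MT\theta$.

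Put $\Lambda=H_2(X)$, and let $B$ be the homotopy pullback of
\[
BSO(4)\xrightarrow{\,w_2\,}K(\Z/2,2)\xleftarrow{\,w_2(X)\,}K(\Lambda,2).
\]
Then $B$ is simply connected, $\pi_2(B)=\Lambda$, and $H^*(B;\Q)=\Q[\eu,p_1]\otimes\operatorname{Sym}H^2(X;\Q)$. Since $L$ is even, $X_\infty$ has a $\theta$-structure inducing the projection $\Lambda\oplus L\to\Lambda$. It is $2$-connected on each $X_n$. On each punctured summand $\sss$ the map to $B$ is null-homotopic, and the structure is standard.

The cohomology of $(X_n,\partial X_n)$ vanishes in degrees $0$ and $1$ with any coefficients. So the spaces of maps from $X_n$ to $K(\Lambda,2)$ and to $K(\Z/2,2)$, relative to the boundary, have contractible components. It follows that the space of $\theta$-structures relative to the boundary has contractible components, and that these are distinguished by the induced element of $\Hom(H_2(X_n),\Lambda)$. An isometry preserves the orthogonal projection to $\Lambda$ exactly when it fixes $\Lambda$ pointwise. Therefore the component of the moduli space containing $X_n$ is $B(\cG\cap\cD_n)$, and $H_*(B\cG)\cong H_*(\Omega^\infty_0MT\theta)$.

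The Thom spectrum $MT\theta$ is bounded below and has finitely generated homology groups. Hence its homotopy groups are finitely generated, and so are the homology groups of $\Omega_0^\infty MT\theta$. The rational cohomology of $\Omega_0^\infty MT\theta$ is free on $H^{>0}(MT\theta;\Q)\cong H^{>4}(B;\Q)$, and the generator corresponding to $c$ pulls back to $\kappa_c$.
\end{proof}

\section{Families of diffeomorphisms and families of circles}\label{S:circles}

This section contains the geometry of the proof. It rests on the following case of multiple disjunction. For a set $S$ of indices, $Q_S$ denotes the union of the $Q_i$ with $i\in S$.

\begin{theorem}[{Goodwillie--Klein~\cite[Theorems B and C]{GK}}]\label{T:GK}
Let $M$ be a smooth $4$-manifold and let $r\geq2$. The following cubes, indexed by $S\subset\{1,\dots,r\}$, are $(r-1)$-cartesian, so that their total homotopy fibers are $(r-2)$-connected:
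\begin{enumerate}
\item $\Emb(Q_S,M)$, where $Q_1,\dots,Q_r$ are disjoint copies of $S^1\times D^3$;
\item $\Emb(\overline{S^1\times D^3\setminus Q_S},M)$, where $Q_i=I_i\times D^3$ for disjoint arcs $I_1,\dots,I_r\subset S^1$.
\end{enumerate}
\end{theorem}

This is their estimate $3-n+\sum_i(n-q_i-2)$, with $n=4$ and all handle dimensions $q_i=1$.

\subsection{Pushing circles}
For $u,v\in L$ with $u\cdot u=u\cdot v=0$, the \emph{Eichler transvection} $E(u,v)\in\Gamma$ is
\[
E(u,v)(x)=x+(x\cdot v)u-(x\cdot u)v-\tfrac12(v\cdot v)(x\cdot u)u .
\]
One checks that $E(u,v)E(u,v')=E(u,v+v')$ and that $gE(u,v)g^{-1}=E(gu,gv)$ for $g\in\Gamma$. When $u$ and $v$ range over a subgroup on which the form vanishes, the $E(u,v)$ commute and are additive in both variables.

For $I\subset\{1,\dots,n\}$, let $X_n^I$ be $X_n$ with the surgeries indexed by $I$ undone. A diffeomorphism of $X_n^I$ that is the identity near the boundary and on all $\nu_i$ with $i\in I$ determines an element of $\cD_n$.

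\begin{lemma}[{Wall~\cite{wall1}}]\label{L:push}
Let $i\in I$, and let $v$ lie in the sum of the $L_j$ with $j\leq n$ and $j\notin I$. There is a path $t(s)$, $0\leq s\leq1$, of diffeomorphisms of $X_n^I$ such that:
\begin{enumerate}
\item each $t(s)$ is the identity near the boundary and on $\beta_j$ for $j\in I\setminus\{i\}$;
\item $t(1)$ is the identity;
\item $t(0)$ is the identity on $\nu_i$, and determines an element of $\cG$ inducing $E(e_i,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We recall the construction. The complement in $X_n^I$ of the balls $\beta_j$, $j\in I\setminus\{i\}$, is simply connected. So it contains a loop of maps of the circle, based at the core of $\nu_i$, whose trace is a torus of class $v$. By general position this is a loop of embeddings. Since $w_2(v)=0$, the normal framing returns to itself, and we get a loop of embeddings of $\nu_i$. Isotopy extension, with time reversed, gives a path $t(s)$ satisfying (1) and (2), with $t(0)$ the identity on $\nu_i$.

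The resulting diffeomorphism of $X_n$ fixes $e_i$. A class $x$ orthogonal to $L_i$ is represented by a surface disjoint from the $i$th summand. During the isotopy this surface crosses the circle $\pm x\cdot v$ times algebraically, so $x$ is sent to $x\pm(x\cdot v)e_i$. Reversing the loop if necessary makes the sign positive. An isometry is determined by its restriction to $e_i^\perp$, which proves (3).
\end{proof}

\subsection{Commutators and cubes of diffeomorphism groups}

\begin{definition}
A tame $\Gamma$-module $A$ \emph{satisfies} $(R_r)$ if, for each $a\in A$ and all sufficiently large $m$,
\begin{equation}\tag{$R_r$}
\bigl(E(e_{m+1},v_1)-1\bigr)\cdots\bigl(E(e_{m+r},v_r)-1\bigr)\,a=0
\quad\text{for all } v_1,\dots,v_r\in L_{\leq m}.
\end{equation}
\end{definition}

\begin{proposition}\label{P:relation}
For $k\geq1$, the module $\pi_k(\cD)$ satisfies $(R_{k+3})$.
\end{proposition}

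\begin{proof}
Put $r=k+3$. Take $m$ so large that $a$ is represented by a based map $\alpha\colon S^k\to\cD_m$. Let $M=X_{m+r}^I$ with $I=\{m+1,\dots,m+r\}$, and put $Q_i=\nu_{m+i}$. For $S\subset\{1,\dots,r\}$, let $G_S$ be the group of diffeomorphisms of $M$ that are the identity near $\partial M$ and on $Q_S$. These groups form a cube of inclusions. Its total homotopy fiber is the space $F$ of maps $c\colon[0,1]^r\to G_\emptyset$ satisfying, for each $i$,
\begin{equation}\label{E:faces}
c(s)\in G_{\{i\}}\ \text{ if } s_i=0,\qquad c(s)=\mathrm{id}\ \text{ if } s_i=1 .
\end{equation}

Isotopy extension gives fiber sequences $G_S\to G_\emptyset\to\Emb(Q_S,\operatorname{int}M)$, natural in $S$. The constant cube $G_\emptyset$ has contractible total fiber. So $F$ is weakly equivalent to the loop space of the total fiber in Theorem~\ref{T:GK}(1). It is therefore $(r-3)$-connected, and $\pi_k(F)=0$.

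Let $t_i(s)$ be the path that Lemma~\ref{L:push} provides for the index $m+i$ and the class $v_i$. For $z\in S^k$ define
\[
c_z(s_1,\dots,s_r)=\bigl[t_1(s_1),\bigl[t_2(s_2),\dots,[t_r(s_r),\alpha(z)]\dots\bigr]\bigr].
\]
If $s_i=1$, then $t_i(s_i)=\mathrm{id}$ and the commutator is trivial. If $s_i=0$, then every diffeomorphism in the formula is the identity on $Q_i$. Indeed, this holds for $t_i(0)$ by Lemma~\ref{L:push}(3), for the other $t_j(s_j)$ by Lemma~\ref{L:push}(1), and for $\alpha(z)$ because it is supported in $X_m$. So \eqref{E:faces} holds, and $z\mapsto c_z$ is a based map $S^k\to F$. It must be null-homotopic.

Evaluate at $s=(0,\dots,0)$ and apply $G_{\{1,\dots,r\}}\to\cD$. We find that the family
\[
z\longmapsto\bigl[t_1(0),\dots,[t_r(0),\alpha(z)]\dots\bigr]
\]
is trivial in $\pi_k(\cD)$. In the homotopy groups of a topological group, pointwise multiplication induces addition. So taking the commutator with a fixed $g$ acts as $g-1$, and the displayed family represents the left side of $(R_r)$.
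\end{proof}

\subsection{The space of circles}
If an embedding space $\Emb(N,X_\infty)$ is based at an embedding with image in $X_0$, then the maps $\hat\sigma$ give it an action of $\Sigma$ up to based homotopy. A compact family of embeddings lies in some $X_n$, so the resulting modules are tame.

\begin{lemma}\label{L:circles}
Let $N$ be $S^1\times D^3$ or a finite disjoint union of $4$-balls, with a base embedding in $\operatorname{int}X_0$. Then $\pi_j(\Emb(N,X_\infty))$ has finite type for $j\geq2$.
\end{lemma}

\begin{proof}
Let $Y$ be the complement in $X_\infty$ of finitely many balls in $X_0$. It is simply connected, $H_2(Y)=H_2(X)\oplus L$, and its other homology groups are finitely generated. By Lemma~\ref{L:serre} its homotopy groups have finite type. So do the homotopy groups of its frame bundle in degrees $j\geq2$. For a union of balls, forgetting one ball is a fibration of embedding spaces whose fiber is equivalent to such a frame bundle. This case follows by induction on the number of balls.

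For $N=S^1\times D^3$, use the cube in Theorem~\ref{T:GK}(2) with $r=j+2$. Its total fiber is $j$-connected. Every vertex other than $\Emb(N,X_\infty)$ is a space of embeddings of a union of balls. The long exact sequences of the iterated fibers are $\Sigma$-equivariant. They give $\pi_j(\Emb(N,X_\infty))$ a finite filtration by subquotients of homotopy groups of the other vertices, in degrees at least $j$. Now apply Lemma~\ref{L:type}(1).
\end{proof}

\section{Finite generation}\label{S:finite}

We now combine Proposition~\ref{P:relation} with the following algebraic result, which is proved in Section~\ref{S:trans}.

\begin{theorem}[Transvection Theorem]\label{T:trans}
Let $A$ be a tame $\Gamma$-module satisfying $(R_r)$.
\begin{enumerate}
\item If $r=1$, then $\Gamma$ acts trivially on $A$.
\item For any $r$, every finitely generated $\Gamma$-submodule of $A$ has finite type.
\end{enumerate}
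\end{theorem}

Pushing a single circle accounts for all of $\pi_k(\cD)$ except a trivial module.

\begin{proposition}\label{P:sub}
For $k\geq1$, the module $A=\pi_k(\cD)$ has a $\Gamma$-submodule $A_0$ of finite type such that $\Gamma$ acts trivially on $A/A_0$.
\end{proposition}

\begin{proof}
Let $Z$ be $X_\infty$ with the first surgery undone. Let $G\subset\Diff_c(Z)$ be the group of compactly supported diffeomorphisms that are the identity on $\nu_1$. The fiber sequence $G\to\Diff_c(Z)\to\Emb(\nu_1,Z)$ gives a homomorphism
\[
\delta\colon\pi_{k+1}(\Emb(\nu_1,Z))\to\pi_k(G)\to\pi_k(\cD).
\]
It is $\Sigma^{(1)}$-equivariant, because $\hat\sigma\in G$ for $\sigma\in\Sigma^{(1)}$. After shifting indices $Z$ is a copy of $X_\infty$, so the source of $\delta$ is finitely generated over $\Sigma^{(1)}$ by Lemma~\ref{L:circles}. Let $A_0$ be the $\Gamma$-submodule generated by the image of $\delta$. It is finitely generated over $\Gamma$. By Proposition~\ref{P:relation} and Theorem~\ref{T:trans}(2), it has finite type.

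By Theorem~\ref{T:trans}(1), it remains to show that $A/A_0$ satisfies $(R_1)$. Let $a$ be represented by $\alpha\colon S^k\to\cD_m$ and let $v\in L_{\leq m}$. Let $\sigma$ exchange $1$ and $m+1$. The family $\hat\sigma\alpha\hat\sigma^{-1}$ is the identity on the first summand, so it defines a class $a'\in\pi_k(G)$ mapping to $\sigma a$.

Since $\sigma v$ is orthogonal to $L_1$, Lemma~\ref{L:push} gives an element $t\in G$ that induces $E(e_1,\sigma v)$ and is isotopic to the identity in $\Diff_c(Z)$. Then $ta'-a'$ dies in $\pi_k(\Diff_c(Z))$. By exactness, $(E(e_1,\sigma v)-1)\sigma a$ lies in the image of $\delta$. Applying $\sigma^{-1}$ gives $(E(e_{m+1},v)-1)a\in A_0$.
\end{proof}

The remaining trivial module is controlled by stable homology.

\begin{theorem}\label{T:type}
For all $k\geq1$, the $\Gamma$-modules $\pi_k(\cD)$, $H_k(\cD^0)$ and $H_k(B\cT)$ have finite type.
\end{theorem}

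\begin{proof}
We show by induction that all homotopy groups of $B\cT$ have finite type. The fundamental group is finite by Lemma~\ref{L:pi0}. Suppose that $k\geq1$ and that $\pi_j(B\cT)$ has finite type for $j\leq k$. Put $A=\pi_{k+1}(B\cT)=\pi_k(\cD)$. By Lemma~\ref{L:serre}, $H_q(B\cT)$ has finite type for $q\leq k$. Moreover, the Hurewicz map
\[
h\colon A\to H_{k+1}(B\cT)
\]
has kernel and cokernel of finite type.

Consider the spectral sequence of the fibration $B\cT\to B\cG\to B\Gamma$:
\[
E^2_{p,q}=H_p(\Gamma;H_q(B\cT))\ \Longrightarrow\ H_{p+q}(B\cG).
\]
By Lemma~\ref{L:arith}, $E^2_{p,q}$ is finitely generated for $q\leq k$. All differentials into position $(0,k+1)$ start in those rows, and $E^\infty_{0,k+1}$ is finitely generated by Proposition~\ref{P:GRW}. Hence the group of coinvariants $E^2_{0,k+1}=H_{k+1}(B\cT)_\Gamma$ is finitely generated. There are exact sequences
\begin{gather*}
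H_1(\Gamma;\operatorname{coker}h)\to(\operatorname{im}h)_\Gamma\to H_{k+1}(B\cT)_\Gamma,\\
(\ker h)_\Gamma\to A_\Gamma\to(\operatorname{im}h)_\Gamma .
\end{gather*}
Together with Lemma~\ref{L:arith}, they show that $A_\Gamma$ is finitely generated.

The trivial module $A/A_0$ of Proposition~\ref{P:sub} is a quotient of $A_\Gamma$, so it is finitely generated. Since $A_0$ has finite type, so does $A$. This completes the induction. The statements about homology follow from Lemma~\ref{L:serre}, applied to the simple spaces $\cD^0$ and $B\cT$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:FI}]
Let $A$ be the relevant module from Theorem~\ref{T:type}. By definition, $\bar A(X\#n(\sss))$ is the image in $A$ of the corresponding group for $X_n$. This image is fixed pointwise by $\Sigma^{(n)}$. It is preserved by permutations of $1,\dots,n$, since these are realized in $\cD_n$. So the images form an $\mathrm{FI}$-submodule of $U(A)$. By Lemma~\ref{L:type}(3) and~\cite{CEFN}, this submodule is finitely generated. In particular, $\bar A(X)$ is a finitely generated abelian group.
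\end{proof}

\section{Consequences for characteristic classes}\label{S:conseq}

Kupers and Randal-Williams~\cite{KRW} computed the algebraic part of the stable rational cohomology of Torelli groups in even dimensions at least $6$. Their method needs finite-dimensional representations as input. Theorem~\ref{T:type} supplies these in dimension $4$, and we adapt their argument.

We use the theorems of Margulis and Borel in the form given in~\cite[Theorems 2.2 and 2.3]{KRW} and the paragraph following them. Put
\[
R=H^*(\Gamma;\Q)=\Q[\sigma_4,\sigma_8,\dots].
\]
For $n\geq4$, every finite-dimensional representation $V$ of $\Gamma_n$ over $\Q$ is semisimple, and the cup product $R^p\otimes V^{\Gamma_n}\to H^p(\Gamma_n;V)$ is an isomorphism for $p<n-1$.

\begin{lemma}\label{L:borel}
Let $A$ be a $\Gamma$-module of finite type and let $V=A\otimes\Q$. Then $V^\Gamma\to V_\Gamma$ is injective, and $R^p\otimes(V^*)^\Gamma\to H^p(\Gamma;V^*)$ is an isomorphism of finite-dimensional vector spaces.
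\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:type}(3) to $A$ modulo torsion. It shows that $V$ is the union of the finite-dimensional $\Gamma_n$-representations $V_n=V^{\Gamma^{(n)}}$. By semisimplicity, a non-zero invariant vector is non-zero in $(V_n)_{\Gamma_n}$ for all large $n$, and hence in $V_\Gamma$.

The dual of Borel's theorem says that $H_p(\Gamma_n;V_n)\to H_p(\Gamma;\Q)\otimes(V_n)_{\Gamma_n}$ is an isomorphism for large $n$. Pass to the direct limit and dualize. The space $V_\Gamma$ is finite-dimensional because $A$ is finitely generated over $\Gamma$.
\end{proof}

\begin{proposition}\label{P:onto}
The restriction map $H^q(B\cG;\Q)\to H^q(B\cT;\Q)^\Gamma$ is surjective for all $q$.
\end{proposition}

\begin{proof}
Write $M=H^*(B\cG;\Q)$ and $C^q=H^q(B\cT;\Q)^\Gamma$. By Atiyah's family signature theorem~\cite{atiyah}, the generator $\sigma_{4j}$ can be chosen to pull back to $\kappa_{\mathcal L_{j+1}}$, where $\mathcal L_{j+1}$ is the Hirzebruch class. The constant summand $H_2(X)$ contributes nothing to this formula in positive degrees.

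The coefficient of $p_1^{j+1}$ in $\mathcal L_{j+1}$ is a non-zero Taylor coefficient of $x/\tanh x$. So the $\mathcal L_{j+1}$ are non-zero elements of $\Q[\eu,p_1]$ of distinct degrees. By Proposition~\ref{P:GRW}, the $\kappa_{\mathcal L_{j+1}}$ are part of a set of polynomial generators for $M$. Thus $M$ is a free $R$-module.

By Theorem~\ref{T:type} and Lemma~\ref{L:borel}, the cohomology spectral sequence of $B\cT\to B\cG\to B\Gamma$ has $E_2^{p,q}=R^p\otimes C^q$. Suppose that restriction is surjective in degrees less than $q$, and lift a homogeneous basis of $C^{<q}$ to $M$. Since $R^{>0}M$ restricts to zero on the fiber, the lifts are linearly independent modulo $R^{>0}M$. Since $M$ is free, they are linearly independent over $R$.

In total degree $q+1$, the $R$-span of the lifts therefore has dimension $\sum_{p\geq2}\dim E_2^{p,q+1-p}$. This span lies in filtration at least $2$, which has dimension $\sum_{p\geq2}\dim E_\infty^{p,q+1-p}$. So no non-zero differential reaches any of these positions. They are the targets of all differentials leaving $E_2^{0,q}$, and hence restriction is surjective in degree $q$.
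\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MMM}]
The $\kappa_c$ are pulled back from $B\cT$, so their products vanish on stably trivial classes. Conversely, suppose that a class has non-zero image $y\in H_k(B\cT;\Q)$. By Lemma~\ref{L:pi0}(1) with $n=0$, the class $y$ is $\Gamma$-invariant. By Lemma~\ref{L:borel} it is non-zero in the coinvariants, so some $\Gamma$-invariant cohomology class is non-zero on $y$. By Propositions~\ref{P:onto} and~\ref{P:GRW}, that cohomology class is a polynomial in the $\kappa_c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:top}]
The vertical tangent microbundle of an oriented topological bundle has an Euler class and rational Pontryagin classes; see~\cite{ERW}. The extension of classes in $H^2(X;\Q)$ over the total space uses only the section and the trivial action on homology. So every $\kappa_c$ is pulled back from $B\THomeo(X,B^4)$, and Theorem~\ref{T:MMM} applies.
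\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:loops}]
By Theorem~\ref{T:main}, the image of $\pi_1(\Diff(X,B^4))$ in $\pi_1(\cD)$ is finitely generated. Let $N$ be the order of its torsion subgroup. Then (1) says that $\alpha$ vanishes in $\pi_1(\cD)\otimes\Q$.

The space $B\cT$ is simple with finite fundamental group, so $\pi_1(\cD)\otimes\Q\cong H_2(B\cT;\Q)$. By Theorem~\ref{T:MMM}, condition (1) holds exactly when $\kappa_{xyz}$, $\kappa_{xp_1}$ and $\kappa_{x\,\eu}$ vanish on the bundle over $S^2$ for all $x,y,z\in H^2(X;\Q)$. By polarization this is (2). The last assertion follows from Corollary~\ref{C:top}.
\end{proof}

\section{Applications to spaces of spheres}\label{S:emb}

We pass from embeddings to diffeomorphisms by doing surgery on the sphere or blowing it down.

\begin{proof}[Proof of Theorem~\ref{T:emb}]
Let $N$ be a closed tubular neighborhood of $J$. Replace it by $N'=S^1\times D^3$ if the self-intersection is $0$, and by $N'=D^4$ if it is $\pm1$. This turns $X$ into a closed simply connected manifold $Y$. Let $G$ be the group of compactly supported diffeomorphisms of $X_\infty$ that are the identity on $N$. It is also the group of compactly supported diffeomorphisms of $Y_\infty$ that are the identity on $N'$. We obtain fiber sequences
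\[
G\to\cD(Y)\to\Emb(N',Y_\infty),\qquad G\to\cD(X)\to\Emb(N,X_\infty).
\]
The group $\Sigma$ acts on both through the maps $\hat\sigma$, with tame homotopy groups.

By Lemma~\ref{L:circles} and Theorem~\ref{T:type}, the first sequence shows that $\pi_j(G)$ has finite type for $j\geq1$. The second then shows that $\pi_k(\Emb(N,X_\infty))$ has finite type for $k\geq2$. The fiber of $\Emb(N,X_\infty)\to\Emb(S^2,X_\infty)$ is equivalent to the group of automorphisms of the normal bundle, whose components are homotopy equivalent to circles. So $\pi_k(\Emb(S^2,X_\infty),J)$ has finite type for $k\geq2$. The image of $\pi_k(\Emb(S^2,X_0),J)$ in this module is fixed by $\Sigma$, and is finitely generated by Lemma~\ref{L:type}(3).
\end{proof}

\section{Proof of the Transvection Theorem}\label{S:trans}

The relation $(R_r)$ concerns transvections $E(u,v)$ in which $u$ is orthogonal to the part of $L$ on which the element $a$ depends. The main step is to deduce a relation that holds on all of $A$ at once. We then use a bounded factorization in $\Gamma$.

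Throughout, $A$ is a tame $\Gamma$-module satisfying $(R_r)$. Say that $m$ is \emph{large for $a$} if $\Gamma^{(m)}$ fixes $a$ and $(R_r)$ holds for $a$ and $m$. Applying elements of $\Gamma^{(m)}$ to the relation then gives
\begin{equation}\label{E:moved}
\bigl(E(u_1,v_1)-1\bigr)\cdots\bigl(E(u_r,v_r)-1\bigr)\,a=0\qquad(v_i\in L_{\leq m})
\end{equation}
whenever $u_1,\dots,u_r$ is a basis of a direct summand of $\langle e_l:l>m\rangle$ or of $\langle f_l:l>m\rangle$.

\subsection{Moving hyperbolic planes}
Let $(u,u')$ be a hyperbolic pair orthogonal to $L_j$, so that $u\cdot u=u'\cdot u'=0$ and $u\cdot u'=1$. Put
\[
w_j(u,u')=E(e_j,u')\,E(f_j,u)\,E(e_j,u').
\]
The three factors act successively by
\[
(u,u')\mapsto(u+e_j,\,u')\mapsto(e_j,\,u'+f_j)\mapsto(e_j,f_j).
\]
They all fix the orthogonal complement of $\langle u,u'\rangle\oplus L_j$.

\begin{proof}[Proof of Theorem~\ref{T:trans}(1)]
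Given $a\in A$ and $g\in\Gamma$, choose $m$ large for $a$ with $g\in\Gamma_m$. By \eqref{E:moved} with $r=1$, the element $a$ is fixed by $E(e_j,v)$ and $E(f_j,v)$ for $j>m$ and $v\in L_{\leq m}$. So it is fixed by
\[
w=\prod_{i=1}^m w_{m+i}(e_i,f_i)\qquad\text{and}\qquad w'=\prod_{i=1}^m w_{m+i}(ge_i,gf_i).
\]
For $i\leq m$, both $w$ and $w'g$ carry $(e_i,f_i)$ to $(e_{m+i},f_{m+i})$. Hence $w^{-1}w'g\in\Gamma^{(m)}$, and $ga=a$.
\end{proof}

Define abelian subgroups of $\Gamma^{(j-1)}$ by
\[
U_j^+=\{E(e_j,v):v\in L_{>j}\},\qquad U_j^-=\{E(f_j,v):v\in L_{>j}\}.
\]
Each is normalized by $\Sigma^{(j)}$, and is isomorphic to $L_{>j}$ as a $\Sigma^{(j)}$-module.

\begin{lemma}\label{L:factor}
For $j\geq1$ we have $\Gamma^{(j-1)}=\Sigma^{(j-1)}\,U_j^+\,U_j^-\,U_j^+\,\Gamma^{(j)}$.
\end{lemma}

\begin{proof}
Given $g\in\Gamma^{(j-1)}$, let $\sigma$ exchange $j$ with an index so large that $\sigma gL_j\subset L_{>j}$. Then $w=w_j(\sigma ge_j,\sigma gf_j)$ lies in $U_j^+U_j^-U_j^+$, as does its inverse, and $w\sigma g\in\Gamma^{(j)}$.
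\end{proof}

\subsection{Unipotence}
Write $\Delta(U)$ for the augmentation ideal of $\Z[U]$, and put $D=r(2r-1)$.

\begin{proposition}\label{P:unip}
For every $j$, the ideals $\Delta(U_j^\pm)^{2D}$ annihilate $A$.
\end{proposition}

\begin{proof}
Put $e=e_j$. It suffices to prove that
\begin{equation}\label{E:goal}
\prod_{i=1}^{D}\bigl(E(e,v_i)-1\bigr)\,A=0\qquad\text{for all }v_1,\dots,v_D\in\langle e_l:l>j\rangle .
\end{equation}
To see this, conjugate by isometries that exchange $e_l$ and $f_l$ for finitely many $l$. This gives the same statement with $f_j$ in place of $e_j$, with $\langle f_l:l>j\rangle$ in place of $\langle e_l:l>j\rangle$, or with both changes. Each $U_j^\pm$ is thus a product of two subgroups whose augmentation ideals act with vanishing $D$th power.

Fix $a\in A$, and choose $m$ large for $a$ such that $e$ and all the $v_i$ lie in $L_{\leq m}$. Put $V=\langle e_l:j<l\leq m\rangle$. Let $\mathcal R$ be the group ring of the abelian group generated by all $E(u,v)$ with $u,v\in\langle e_l:l\geq1\rangle$. For $u\in\langle e_l:l\geq1\rangle$, let $J(u)\subset\mathcal R$ be the ideal generated by the elements $E(u,v)-1$ with $v\in V$. We must show that $J(e)^Da=0$. Additivity of $E(u,v)$ in $u$ gives
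\begin{equation}\label{E:split}
J(e)\subset J(e_l)+J(e_l-e)\qquad\text{for every } l.
\end{equation}

Choose disjoint sets $N_1,\dots,N_r$ of indices greater than $m$, each with $2r-1$ elements. Put
\[
y_i=E\Bigl(\sum_{l\in N_i}f_l,\ e\Bigr),\qquad y_S=\prod_{i\in S}y_i\quad\text{for }S\subset\{1,\dots,r\}.
\]
The $y_i$ commute. The isometry $y_i$ sends $e_l$ to $e_l-e$ for $l\in N_i$ and fixes all the other $e_l$. In particular, it fixes $e$ and $V$. We now apply \eqref{E:moved} in two ways.

First, apply it to $y_1,\dots,y_r$. This gives
\begin{equation}\label{E:sum}
a=-\sum_{S\neq\emptyset}(-1)^{|S|}\,y_Sa .
\end{equation}
Second, for each $r$-element subset $K\subset N_i$, it shows that the ideal $\prod_{l\in K}J(e_l)$ annihilates $a$. Conjugating by $y_S$, we see that $\prod_{l\in K}J(e_l-e)$ annihilates $y_Sa$ whenever $i\in S$. Put
\[
\mathfrak a_i=\sum_{K\subset N_i,\ |K|=r}\ \prod_{l\in K}J(e_l-e).
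\]
Since $\mathcal R$ is commutative, $\mathfrak a_1\cdots\mathfrak a_r$ annihilates $y_Sa$ for every non-empty $S$. By \eqref{E:sum}, it annihilates $a$.

Finally, multiply the inclusions \eqref{E:split} over all $l\in N_i$. In each term of the expansion, at least $r$ of the $2r-1$ factors are of the same kind. Therefore
\[
J(e)^{2r-1}\subset\Ann_{\mathcal R}(a)+\mathfrak a_i .
\]
Taking the product over $i$ gives $J(e)^D\subset\Ann_{\mathcal R}(a)+\mathfrak a_1\cdots\mathfrak a_r=\Ann_{\mathcal R}(a)$. This proves \eqref{E:goal}.
\end{proof}

\subsection{Finite type}

\begin{proof}[Proof of Theorem~\ref{T:trans}(2)]
It is enough to treat the submodule generated by one element $a$. We show by downward induction on $j$ that $B_j=\Z[\Gamma^{(j)}]a$ is finitely generated over $\Sigma^{(j)}$. For large $j$ we have $B_j=\Z a$, and the case $j=0$ is the theorem.

Let $U=U_j^\pm$. The $\Sigma^{(j)}$-module $\Z[U]/\Delta(U)^{2D}$ is tame, and has a finite filtration by quotients of tensor powers of $U\cong L_{>j}$. So it has finite type. If $B\subset A$ is a $\Sigma^{(j)}$-submodule of finite type, Proposition~\ref{P:unip} gives an equivariant surjection
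\[
\bigl(\Z[U]/\Delta(U)^{2D}\bigr)\otimes B\longrightarrow\Z[U]\,B .
\]
Hence $\Z[U]B$ has finite type by Lemma~\ref{L:type}(2). Applying this three times, we see that
\[
B'=\Z[U_j^+]\,\Z[U_j^-]\,\Z[U_j^+]\,B_j
\]
is finitely generated over $\Sigma^{(j)}$. By Lemma~\ref{L:factor} we have $B_{j-1}=\Z[\Sigma^{(j-1)}]B'$, which is finitely generated over $\Sigma^{(j-1)}$.
\end{proof}

\begin{remark}
We end with two questions that our arguments leave open.
\begin{enumerate}
\item By Theorem~\ref{T:main}, the topologically trivial elements of $\pi_k(\Diff(X,B^4))$ have finitely generated image in $\pi_k(\cD)$. For $k=1$ this image is finite by Corollary~\ref{C:loops}, but we do not know whether it is zero. For $k\geq2$, Corollary~\ref{C:top} shows only that it lies in the kernel of the Hurewicz map to $H_{k+1}(B\cT;\Q)$. What is this image?
\item The theorem of~\cite{BKK} allows finite fundamental groups. Does Theorem~\ref{T:main} hold in that generality? Our proof would need replacements for Lemmas~\ref{L:pi0} and~\ref{L:arith}.
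\end{enumerate}
\end{remark}

\end{document}
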